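\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Mob}{\mathbb{S}}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

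\begin{document}

\title[Conformal actions and simple Lie groups]{Conformal actions, simple Lie groups, and orbits in the M\"obius sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which non-compact simple Lie groups act conformally on a closed pseudo-Riemannian manifold of signature $(p,q)$, $p+q\ge3$? We show that these are, up to local isomorphism, exactly the simple subgroups of $\mathrm{O}(p+1,q+1)$. Moreover, the manifold is conformally flat unless the Lie algebra of the group embeds into $\so(p,q)$. No analyticity and no invariant measure are assumed. This determines, for every non-compact simple Lie group, the smallest index of a closed manifold on which it acts conformally, and it shows that every manifold attaining this index is conformally flat. In particular, it settles the case of $\mathrm{F}_{4(-20)}$ left open by Pecastaing. One step of the proofs resembles an argument of Alt, Di Scala and Leistner from conformal holonomy, in which the curvature is confined to the stabiliser of a null line and then excluded by the orbit structure of the M\"obius sphere.
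\end{abstract}

\maketitle

\section{Introduction and statement of results}

The automorphism group of a geometric structure on a closed manifold is expected to be no more complicated than that of the homogeneous model. For metrics and simple groups this is a theorem of Zimmer \cite{Z86}: if a non-compact simple Lie group acts non-trivially by isometries on a closed manifold of signature $(p,q)$, then its Lie algebra embeds into $\so(p,q)$. The proof depends on the invariant volume, which a conformal action need not have.

The model of conformal geometry is the M\"obius sphere $\Mob^{p,q}$ of null lines in $\R^{p+1,q+1}$, also called the Einstein universe. The conformal version of the problem is therefore whether a simple group of conformal transformations of a closed manifold locally embeds into $\mathrm{O}(p+1,q+1)$. Comparisons of this kind with the model are the subject of \cite{BFM} and \cite{FM}. A quantitative form was studied by Pecastaing \cite{P19}: given $G$, find the smallest index $\min(p,q)$ of a closed manifold on which $G$ acts conformally, and describe the manifolds that attain it.

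Throughout, $(M,[g])$ is a smooth, connected, closed conformal manifold of signature $(p,q)$, with $p\le q$ and $p+q\ge3$. By $G$ we denote a connected Lie group whose Lie algebra $\g$ is simple and non-compact. All actions are smooth, conformal and non-trivial. Answers are known at the two extremes of the real rank.

\begin{theo}[{\cite{Z87,BN,FZ,P19}}]\label{known}
Let $G$ act on $(M,[g])$.
\begin{enumerate}
\item The real rank of $G$ is at most $p+1$. If equality holds, then $\g\simeq\so(p+1,k)$ for some $k$, and $M$ is conformally flat.
\item If $\g$ is $\mathfrak{su}(1,k)$ or $\mathfrak{sp}(1,k)$ with $k\ge2$, or $\mathfrak{f}_{4(-20)}$, then $p$ is at least $1$, $3$ or $9$, respectively. In the first two cases equality implies that $M$ is conformally flat.
\end{enumerate}
\end{theo}

Beyond this, the Lorentzian case is understood \cite{P18,P19}, and there are lower bounds for the index in terms of the restricted root system \cite{P20}. Melnick and Neusser \cite{MN} obtained a rigidity theorem for special pseudo-unitary groups acting on closed, simply connected, analytic manifolds, and transitive essential actions are treated in \cite{BDRZ}. To our knowledge the general problem has remained open. Our first result solves it.

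\begin{theo}\label{embedding}
If $G$ acts on $(M,[g])$, then $\g$ is isomorphic to a subalgebra of $\so(p+1,q+1)$.
\end{theo}

Conversely, every subgroup of $\mathrm{O}(p+1,q+1)$ acts on $\Mob^{p,q}$. The second result shows that a curved manifold obeys the same restriction as in Zimmer's theorem for isometries.

\begin{theo}\label{flat}
If $G$ acts on $(M,[g])$ and $\g$ is not isomorphic to a subalgebra of $\so(p,q)$, then $(M,[g])$ is locally conformally flat.
\end{theo}

Under one more algebraic condition the manifold is determined globally.

\begin{theo}\label{global}
In the situation of Theorem \ref{flat}, assume that $\g$ has no non-trivial irreducible real representation of dimension $p+1$. Then the developing map $\widetilde M\to\Mob^{p,q}$ is a covering. In particular, if $p\geq2$, then $M$ is a quotient of $S^p\times S^q$ by a finite group of conformal transformations.
\end{theo}

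The additional condition cannot be omitted, see Remark \ref{sharp}. Let $r(\g)$ be the smallest integer $r$ such that $\g$ embeds into $\so(r,t)$ for some $t\ge r$. Pecastaing's problem then has the following answer.

\begin{cor}\label{index}
The smallest index of a closed manifold of dimension at least $3$ on which a group with Lie algebra $\g$ acts is $r(\g)-1$. Every such manifold of index $r(\g)-1$ is locally conformally flat. For example:
\[
\begin{array}{c|c|c|c|c|c|c|c}
\g&\mathfrak{sl}_m\R,\ m\ge5&\g_{2(2)}&\mathfrak{f}_{4(-20)}&\mathfrak{f}_{4(4)}&\fe_{6(6)}&\fe_{7(7)}&\fe_{8(8)}\\ \hline
r(\g)-1&m-1&2&9&11&26&55&119
\end{array}
\]
\end{cor}

In particular we obtain the case that is missing from Theorem \ref{known}.

\begin{cor}\label{f4}
If $\mathrm{F}_{4(-20)}$ acts on a closed manifold of signature $(9,q)$, then $q\geq15$ and the manifold is conformally a finite quotient of $S^9\times S^q$.
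\end{cor}

The method has parallels in conformal holonomy. Alt, Di Scala and Leistner \cite{ADL} proved that a holonomy reduction to the irreducible $\mathrm{SO}(2,1)\subset\mathrm{SO}(3,2)$ forces conformal flatness. Their observation is that the curvature of the normal Cartan connection is tied to the stabiliser of a null line, and that the orbits of the subgroup in the M\"obius sphere leave no room for it. For other subgroups they control stabilisers through their invariance under a Cartan involution, using the Karpelevich--Mostow theorem. The holonomy question itself has since been answered by Hammerl \cite{H}. Incidentally, the action of $\mathrm{F}_{4(-20)}$ on $\Mob^{9,15}$ is the octonionic member of the series of actions studied in \cite{ADL}.

These two ideas have analogues here, with a group of symmetries in place of the holonomy group. The difficulty is that no subgroup of $\mathrm{O}(p+1,q+1)$ is given in advance: the Cartan connection provides only linear maps $\g\to\so(p+1,q+1)$, and the curvature prevents them from being homomorphisms. In Section \ref{background} we pass from such a map to one whose stabiliser is invariant under a Cartan involution, and this produces a homomorphism. In Section \ref{orbits} we show that at suitable points all derivatives of the curvature are invariant under the resulting subgroup, and that its orbit in the M\"obius sphere forces them to vanish. The theorems are proved in Section \ref{applications}. The corresponding embedding problem for groups that are not simple is not addressed here.

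\section{Cartan geometry and conformal actions}\label{background}

\subsection{The normal Cartan geometry}
We refer to \cite[Sections 1.5 and 1.6]{CS} for the following facts. Put $V=\R^{p+1,q+1}$ and $\fo=\so(V)\simeq\Lambda^2V$, equipped with the trace form. Fix a null line $\ell\subset V$. Let $P\subset\mathrm{O}(V)$ be the stabiliser of one of its rays, and $\p$ the Lie algebra of $P$. Then
\[
\p^\perp=\ell\wedge\ell^\perp,\qquad \fo/\p\simeq\Hom(\ell,\ell^\perp/\ell).
\]
The algebra $\p$ acts conformally on $\fo/\p$, with abelian kernel. Hence a simple subalgebra of $\p$ embeds into $\so(p,q)$.

Let $\pi:\G\to M$ be the principal $P$-bundle with the normal Cartan connection $\omega\in\Omega^1(\G;\fo)$. Each $u\in\G_x$ gives a conformal isomorphism $T_xM\simeq\fo/\p$. The curvature is horizontal and torsion-free. So, identifying $\fo^*$ with $\fo$, the curvature function $\kappa$ takes values in $\Lambda^2\p^\perp\otimes\p$. It vanishes on $\pi^{-1}(\mathcal U)$ if and only if the open set $\mathcal U$ is locally conformally flat. Differentiating $k$ times along the vector fields $\omega^{-1}(Y)$, $Y\in\fo$, gives $P$-equivariant functions
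\begin{equation}\label{jets}
\kappa^{(k)}:\G\longrightarrow(\fo^*)^{\otimes k}\otimes\Lambda^2\p^\perp\otimes\p,\qquad k\ge0 .
\end{equation}

\subsection{Conformal vector fields and their stabilisers}
The action of $G$ lifts to $\G$, commutes with $P$ and preserves $\omega$. For $u\in\G$ define
\[
\iota_u:\g\to\fo,\qquad \iota_u(X)=\omega\Big(\tfrac{d}{dt}\Big|_{t=0}\exp(tX)u\Big).
\]
This linear map is injective. Indeed, an infinitesimal automorphism of $\omega$ with a zero vanishes identically, and $\g$ is simple. For $h\in G$ and $b\in P$ we have
\[
\iota_{hub^{-1}}=\Ad(b)\circ\iota_u\circ\Ad(h^{-1}).
\]
We say that $(X,Y)\in\g\oplus\fo$ \emph{annihilates} a linear map $j:\g\to\fo$ if
\[
[Y,j(Z)]=j([X,Z])\quad\text{for all }Z\in\g,
\]
and we put
\[
\h_u=\{(X,Y)\in\g\oplus\p:\ (X,Y)\text{ annihilates }\iota_u\}.
\]
The isotropy algebra of $x=\pi(u)$ is $\g_x=\iota_u^{-1}(\p)$. For $X\in\g_x$ we have $\exp(tX)u=u\exp(t\iota_uX)$. Since the functions $\kappa^{(k)}$ are $G$-invariant, it follows that
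\begin{equation}\label{isotropy}
(X,\iota_uX)\in\h_u\quad\text{and}\quad \iota_u(X)\cdot\kappa^{(k)}(u)=0\qquad\text{for all }X\in\g_x,\ k\ge 0.
\end{equation}

Fix an Iwasawa decomposition $\g=\mathfrak{k}\oplus\fa\oplus\n$ and put $\s=\fa\oplus\n$. Compactness enters through the following special case of the embedding theorem of Bader, Frances and Melnick.

\begin{prop}[\cite{BFM}]\label{bfm}
Every non-empty, closed, $G$-invariant subset of $M$ contains a point $x$ such that, for $u\in\G_x$, the projection of $\h_u$ to $\g$ contains $\s$.
\end{prop}

We recall the reason. The connected solvable group $S$ with Lie algebra $\s$ preserves an ergodic probability measure on the given subset. The orbits of $\Ad(S)\times P$ in $\Hom(\g,\fo)$ are locally closed, so $\iota_u$ lies in a single orbit over almost every point. The quotient of this orbit by $P$ is $\Ad(S)/S'$, where $S'$ is the projection of a stabiliser and has finite index in a real algebraic group. This quotient carries a finite invariant measure. As $\Ad(S)$ is split solvable, the Borel density theorem gives $S'=\Ad(S)$.

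\subsection{Hyperbolic elements}
An element of a real semisimple Lie algebra is \emph{hyperbolic} if it is $\ad$-diagonalisable over $\R$. It is then diagonalisable over $\R$ in every finite-dimensional representation. For hyperbolic $0\ne a\in\g$, let $\fu(a)$ be the sum of the eigenspaces of $\ad(a)$ with positive eigenvalue, and put
\[
\fe(a)=\R a\oplus\fu(a).
\]
The next lemma is standard. It says in particular that $\fe(a)$ is epimorphic in the sense of \cite{BB}.

\begin{lem}\label{epi}
Let $w\neq0$ be a vector in a finite-dimensional $\g$-module with $aw=\lambda w$ and $\fu(a)w=0$. Then $\lambda$ is the largest eigenvalue of $a$ on the submodule generated by $w$. Moreover $\lambda\ge0$, with equality only if $\g w=0$. In particular, a vector annihilated by $\fe(a)$ is annihilated by $\g$.
\end{lem}

\begin{proof}
The first claim follows from the Poincar\'e--Birkhoff--Witt theorem. The trace of $a$ on the submodule is zero, so $\lambda\ge0$. If $\lambda=0$, then $a$ acts as zero on the submodule, and so does the simple algebra $\g$.
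\end{proof}

\subsection{Stabilisers that are invariant under a Cartan involution}
Call a subalgebra $\h\subset\g\oplus\fo$ \emph{large} if its projection to $\g$ contains $\fe(a)$ for some hyperbolic $a\ne0$. Call a homomorphism $\vf:\g\to\fo$ \emph{adapted} to $\h$ if $Y-\vf(X)$ commutes with $\vf(\g)$ for all $(X,Y)\in\h$. The zero homomorphism is always adapted.

The proof of the following lemma uses minimal vectors \cite{RS} and an infinitesimal form of Luna's slice theorem \cite{L}. It is close in spirit to the generalised Jacobson--Morozov theorem \cite{AK,OS}.

\begin{lem}\label{cartan}
Let $\fc\subset\fo$ be a subalgebra that is invariant under a Cartan involution of $\fo$. Let $j:\g\to\fc$ be a linear map annihilated by a large subalgebra $\h\subset\g\oplus\fc$. If the form $b_j(X,Z)=\tr(j(X)j(Z))$ is not zero, then there is a non-zero homomorphism $\psi:\g\to\fc$ adapted to $\h$.
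\end{lem}

\begin{proof}
Put $\fr=\g\oplus\fc$ and $W=\Hom(\g,\fc)$, and let $R\subset\mathrm{GL}(W)$ be the connected group generated by $\fr$. Together with a Cartan involution of $\g$, the given involution defines an involution $\theta$ of $\fr$. It also defines a Euclidean product on $W$ for which the transpose of $Z\in\fr$ is $Z^\top=-\theta Z$.

Let $j_0$ be a vector of least norm in the closure of $R\cdot j$, and let $\fr_0\subset\fr$ be its stabiliser. By minimality, $\langle Zj_0,j_0\rangle=0$ for all $Z\in\fr$. For $Z\in\fr_0$ this gives
\[
|Z^\top j_0|^2=\langle[Z,Z^\top]j_0,j_0\rangle=0 .
\]
So $\fr_0$ is $\theta$-invariant, and therefore it preserves $N=(\fr\cdot j_0)^\perp$.

The map $R\times N\to W$, $(h,\nu)\mapsto h(j_0+\nu)$, is a submersion at $(1,0)$. Hence $R\cdot j$ contains points $j_0+\nu$ with $\nu\in N$ arbitrarily small. Fix a vector space complement of $\fr_0$ in $\fr$. For $Z$ in this complement and $Z_0\in\fr_0$, the component of $(Z+Z_0)(j_0+\nu)$ in $\fr\cdot j_0$ equals that of $Zj_0+Z\nu$. Its norm is at least $(c_1-c_2|\nu|)|Z|$, with constants $c_1,c_2>0$. So for small $\nu$ the stabiliser of $j_0+\nu$ is contained in $\fr_0$. After conjugating $j_0$ and $\theta$ by an element of $R$, we may thus assume that $\h\subset\fr_0$.

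The projection $\g'$ of $\fr_0$ to $\g$ is invariant under a Cartan involution, so it is non-degenerate for the Killing form. The orthogonal projection of $\g$ onto $\g'$ commutes with $\ad(\fe(a))$, and hence with $\ad(\g)$ by Lemma \ref{epi}. Thus $\g'=\g$.

The sum of the Killing form of $\g$ and the trace form of $\fc$ is non-degenerate on the $\theta$-invariant subspaces $\fr_0$ and $\fr_0\cap\fc$. So the ideal $\fr_0\cap\fc$ has a complementary ideal in $\fr_0$. The latter is the graph of a homomorphism $\psi:\g\to\fc$, whose image commutes with $\fr_0\cap\fc$. Hence $\psi$ is adapted to $\h$.

Finally, $b_j$ is invariant under $\fe(a)$, and hence under $\g$. Therefore $j'\mapsto b_{j'}$ is constant on the closure of $R\cdot j$, and $j_0\neq0$. If $\psi$ were zero, then $j_0$ would be annihilated by $\g\oplus0$ and would vanish on $[\g,\g]=\g$.
\end{proof}

Let $\vf:\g\to\fo$ be a homomorphism and $\fc$ the centraliser of its image. By the Karpelevich--Mostow theorem \cite{M}, some Cartan involution of $\fo$ preserves $\vf(\g)$, and hence $\fc$. So $\fo=\fc\oplus\fc^\perp$. Both summands are invariant under $\vf(\g)+\fc$, and $\vf(\g)\subset\fc^\perp$.

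Suppose that $\vf$ is adapted to $\h_u$, and let $j:\g\to\fc$ be the $\fc$-component of $\iota_u$. Projecting the definition of $\h_u$ to $\fc$, and using \eqref{isotropy}, we get
\begin{align}
&(X,Y-\vf X)\text{ annihilates }j&&\text{for }(X,Y)\in\h_u,\label{j1}\\
&j(X)=\iota_uX-\vf X&&\text{for }X\in\g_x.\label{j2}
\end{align}

\begin{prop}\label{hom}
Let $u\in\G_x$ and suppose that $\h_u$ is large. Then there is a homomorphism $\vf:\g\to\fo$ adapted to $\h_u$ such that $\vf(e)=\iota_u(e)$ for every $\ad_\g$-nilpotent $e\in\g_x$.
\end{prop}

\begin{proof}
Fix a hyperbolic $a\neq0$. There are only finitely many isomorphism classes of $\g$-modules of dimension $\dim V$. So we can choose an adapted $\vf$ for which $\tr\vf(a)^2$ is maximal. Let $\fc$ and $j$ be as above.

Let $0\neq e\in\g_x$ be nilpotent. By \eqref{j2} we have to show that $E=j(e)$ vanishes. Suppose it does not. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g$ and put $H=j(h)$. By \eqref{isotropy}, \eqref{j1} and \eqref{j2}, the pair $(e,E)$ annihilates $j$. Hence
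\[
[H,E]=2E,\qquad H=[E,j(f)] .
\]
By Morozov's lemma \cite[Ch.~VIII, \S11]{B}, these two relations imply that $E$ and $H$ belong to an $\mathfrak{sl}_2$-triple in $\fo$. So $H$ is a non-zero hyperbolic element, and $b_j(h,h)=\tr H^2>0$.

The pairs in \eqref{j1} form a large subalgebra of $\g\oplus\fc$. Lemma \ref{cartan} gives a non-zero homomorphism $\psi:\g\to\fc$ adapted to it. Then $\vf+\psi$ is a homomorphism. It is adapted to $\h_u$, because $Y-\vf X-\psi X$ commutes with both $\vf(\g)$ and $\psi(\g)$. Since $\vf(\g)\perp\fc$,
\[
\tr(\vf(a)+\psi(a))^2=\tr\vf(a)^2+\tr\psi(a)^2>\tr\vf(a)^2 .
\]
This contradicts the choice of $\vf$.
\end{proof}

\section{Curvature and orbits in the homogeneous model}\label{orbits}

\subsection{Vanishing of the curvature along an orbit}
The following proposition is the counterpart for symmetries of the flatness argument in \cite[Section 4.1]{ADL}. It does not use compactness.

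\begin{prop}\label{vanish}
Let $u\in\G_x$ and suppose that $\fe(a)\subset\g_x\neq\g$ for a hyperbolic $a\ne0$. Then $\iota_u$ is a homomorphism, and $\kappa^{(k)}(u)=0$ for all $k\geq0$.
\end{prop}

\begin{proof}
Write $\iota=\iota_u$ and $\fu=\fu(a)$. By \eqref{isotropy}, $\h_u$ is large. Let $\vf$ be as in Proposition \ref{hom}, and let $j$ be the $\fc$-component of $\iota$. The elements of $\fu$ are nilpotent, so $\vf=\iota$ on $\fu$. By \eqref{j1}, the map $j$ vanishes on $[\fu,\g]$.

We claim that $a\in[\fu,\g]$. The orthogonal complement of $[\fu,\g]$ for the Killing form is the centraliser of $\fu$. By Lemma \ref{epi}, $\ad(a)$ has only positive eigenvalues on this centraliser, which is therefore orthogonal to $a$. This proves the claim.

Hence $j(a)=0$, and \eqref{j2} shows that $\vf=\iota$ on $\fe(a)$. So $(X,\vf X)$ annihilates $\iota$ for all $X\in\fe(a)$, and by Lemma \ref{epi} for all $X\in\g$. Now $\iota-\vf$ is a map of $\g$-modules with non-zero kernel. Thus $\iota=\vf$.

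By \eqref{isotropy} and Lemma \ref{epi}, the tensor $\kappa^{(k)}(u)$ is invariant under the connected subgroup of $\mathrm{O}(V)$ with Lie algebra $\vf(\g)$. It therefore satisfies \eqref{jets} for the stabiliser of \emph{every} point in the orbit of $\ell$ in the M\"obius sphere. Since $\g_x\ne\g$, this orbit contains a line $\ell'\neq\ell$. Hence
\[
\kappa^{(k)}(u)\in(\fo^*)^{\otimes k}\otimes\Lambda^2\big((\ell\wedge\ell^\perp)\cap(\ell'\wedge\ell'^\perp)\big)\otimes\p .
\]
A bivector that is divisible by both $\ell$ and $\ell'$ lies in the line $\ell\wedge\ell'$. So the middle factor is zero.
\end{proof}

\subsection{Flatness near an orbit}
To pass from Taylor series to neighbourhoods we use a contraction argument of the kind employed in \cite{FZ,FM}.

\begin{prop}\label{near}
In the situation of Proposition \ref{vanish}, suppose that the eigenvalue of $\iota_u(a)$ on $\ell$ is its largest eigenvalue on $V$. Then a neighbourhood of $x$ is locally conformally flat.
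\end{prop}

\begin{proof}
By Proposition \ref{vanish}, the element $D=\iota_u(a)\in\p$ is hyperbolic. By assumption, its eigenvalues on $\fo/\p\simeq\Hom(\ell,\ell^\perp/\ell)$ are non-positive. Choose an $\ad(D)$-invariant complement $\m$ of $\p$. Write $\m=\m_0\oplus\m_-$, where $\m_0$ is the kernel of $\ad(D)$ and $\m_-$ is the sum of the other eigenspaces. Give $\m$ a Euclidean product for which the eigenspaces are orthogonal.

For $Y$ in a small closed ball of $\m$, let $\sigma(Y)$ be the image of $u$ under the time one flow of $\omega^{-1}(Y)$. Then $\pi\circ\sigma$ is a chart around $x$, and we may assume that its image contains no fixed point of $G$. Since $G$ preserves $\omega$ and $\exp(ta)u=u\exp(tD)$, we have
\begin{equation}\label{linear}
\exp(ta)\,\sigma(Y)=\sigma\big(e^{t\a\!\!\!\!\phantom{a}}Y\big)\exp(tD)\qquad(t\ge0),
\end{equation}
where $e^{t\a\!\!\!\!\phantom{a}}Y$ stands for $Y_t:=\Ad(\exp tD)Y$.

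Let $Y\in\m_0$, $u'=\sigma(Y)$ and $x'=\pi(u')$. By \eqref{linear}, $a\in\g_{x'}$ and $\iota_{u'}(a)=D$. By \eqref{isotropy}, $\iota_{u'}$ intertwines $\ad(a)$ and $\ad(D)$. As $\ad(D)$ has no positive eigenvalue on $\fo/\p$,  we get $\fu(a)\subset\g_{x'}$. So Proposition \ref{vanish} applies at $u'$.

Consequently $\kappa\circ\sigma$ vanishes to infinite order along $\m_0$. For each $N$ we thus have $|\kappa(\sigma(Y))|\le C_N|Y_-|^N$, where $Y_-$ is the $\m_-$-component of $Y$. By \eqref{linear} and the equivariance of $\kappa$, there are constants $C,\Lambda,\varepsilon>0$, independent of $N$, such that
\[
|\kappa(\sigma(Y))|=|\exp(-tD)\cdot\kappa(\sigma(Y_t))|\le C\,C_N\,e^{(\Lambda-N\varepsilon)t}|Y_-|^N .
\]
Choosing $N>\Lambda/\varepsilon$ and letting $t\to\infty$ gives $\kappa\circ\sigma=0$.
\end{proof}

\subsection{Subalgebras that do not embed into $\so(p,q)$}
It remains to describe the actions on the model that are relevant for Theorem \ref{flat}.

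\begin{lem}\label{structure}
Suppose that $\g$ does not embed into $\so(p,q)$, and let $\vf:\g\to\fo$ be a non-zero homomorphism. Let $V_0\subset V$ be the space of invariant vectors, $V_1=V_0^\perp$, and $\fc$ the centraliser of $\vf(\g)$.
\begin{enumerate}
\item $V_0$ is definite or zero.
\item Either $V_1$ is irreducible, or $V_1\simeq U\oplus U^*$ with $U$ irreducible and isotropic of dimension $p+1$. In the first case the centraliser of $\vf(\g)$ in $\mathrm{O}(V)$ is compact.
\item Let $\ft\ne0$ be a subspace of $\fc$ consisting of commuting hyperbolic elements. Then $\ft=\R z$, where $z$ has the eigenvalues $\pm1$ on $V_1$ and vanishes on $V_0$. The only possible non-zero eigenvalues of $\ad(z)$ on $\fc$ are $\pm2$, and these occur only if $U\simeq U^*$.
\item If $V_1$ is reducible, then $\g$ has real rank at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-degenerate, non-trivial submodule is indefinite, because $\g$ is not compact. Its orthogonal complement cannot be indefinite, since otherwise the submodule would embed isometrically into $\R^{p,q}$. This proves (1), and it shows that $V_1$ is not an orthogonal sum of two non-zero submodules.

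If $V_1$ is reducible, an irreducible submodule $U\subset V_1$ is therefore isotropic. An invariant complement of $U^\perp$ in $V$ is isomorphic to $U^*$, and its sum with $U$ is non-degenerate, hence equal to $V_1$. We have $\dim U\le p+1$. Equality holds, since otherwise $\g\subset\mathfrak{gl}(U)\subset\so(p,q)$. If $V_1$ is irreducible, the centraliser is a closed subgroup of the product of $\mathrm{O}(V_0)$ and the group of elements of norm one in the division algebra $\mathrm{End}_\g(V_1)$. This proves (2).

Let $0\neq z\in\ft$. It vanishes on the definite space $V_0$. The sum $U_+$ of its positive eigenspaces is an isotropic submodule of $V_1$, so it is irreducible by (2). The same holds for the sum $U_-$ of its negative eigenspaces, and $V_1=U_+\oplus U_-$. Every element of $\ft$ preserves $U_\pm$ and acts there by a scalar. Since $\fc$ preserves $V_0$ and $V_1$, we obtain (3).

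For (4), recall that the algebras of rank one are $\so(1,k)$, $\mathfrak{su}(1,k)$ and $\mathfrak{sp}(1,k)$ with $k\ge2$, and $\mathfrak{f}_{4(-20)}$. Apart from $\so(1,2)$, the least dimension $d$ of a non-trivial real representation is $k+1$, $2k+2$, $4k+4$ and $26$, respectively. It is attained by an orthogonal representation, which is indefinite. If $V_1$ is reducible, then $d\le p+1$, and so $\g\subset\so(p,p)\subset\so(p,q)$. For $\g=\so(1,2)$, reducibility gives $p\ge1$, hence $q\geq 2$, and again $\g\subset\so(p,q)$. Both conclusions contradict the assumption.
\end{proof}

\section{Applications to conformal actions}\label{applications}

\subsection{Proof of Theorem \ref{embedding}}
We first treat points at which the action is locally free.

\begin{lem}\label{free}
Let $x$ and $u$ be as in Proposition \ref{bfm}.
\begin{enumerate}
\item If $\g_x=0$, then $\g$ embeds into $\so(p,q)$.
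\item If $\g_x\neq0$, then $\g_x$ contains a non-zero $e\in\n$ that is a common eigenvector of $\ad(\fa)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\iota_u$ embeds $\g$ into $\fo/\p\simeq\R^{p,q}$. Let $\beta$ be the induced symmetric form on $\g$. Since $\p$ acts conformally and $\h_u$ projects onto a subalgebra containing $\s$, the algebra $\s$ preserves $\R\beta$.

Suppose that $\beta\neq0$ and $\s\cdot\beta=0$. Then $\beta$ is $\g$-invariant by Lemma \ref{epi}, and hence non-degenerate. So $\g\subset\so(\g,\beta)\subset\so(p,q)$.

Otherwise write $\beta=K(Q\,\cdot,\cdot)$, where $K$ is the Killing form. Either $Q=0$, or $[\ad(X),Q]=Q$ for some $X\in\s$. In both cases $Q$ is nilpotent. So $K+t\beta$ is non-degenerate for all $t\in\R$, and it has the same signature $(k_+,k_-)$ as $K$. Let $s_+$ and $s_-$ be the numbers of positive and negative squares of $\beta$. Letting $t\to\pm\infty$ gives $s_+,s_-\le\min(k_+,k_-)$.

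The subspace $\g\subset\R^{p,q}$ contains a positive semi-definite subspace of dimension $\dim\g-s_-$ and a negative semi-definite subspace of dimension $\dim\g-s_+$. Both dimensions are at least $\max(k_+,k_-)$. Hence $p,q\ge\max(k_+,k_-)$, and $\g\subset\so(\g,K)\subset\so(p,q)$.

(2) The subspace $\g_x=\iota_u^{-1}(\p)$ is invariant under the projection of $\h_u$, and hence under $\ad(\s)$. It therefore contains an $\fa$-eigenvector $e$ with $[\n,e]=0$. Applying Lemma \ref{epi} to an element $a$ of the open Weyl chamber shows that $e\in\fu(a)=\n$.
\end{proof}

To prove Theorem \ref{embedding}, apply Proposition \ref{bfm} to $M$. If $\g_x=0$, then $\g$ embeds into $\so(p,q)$. Otherwise take $e$ from Lemma \ref{free} and $\vf$ from Proposition \ref{hom}. Then $\vf(e)=\iota_u(e)\neq0$. As $\g$ is simple, $\vf:\g\to\so(p+1,q+1)$ is injective.\qed

\subsection{Proof of Theorem \ref{flat}}
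Suppose that $\g$ does not embed into $\so(p,q)$ and that $M$ is not locally conformally flat. The support of the curvature is a non-empty, closed, $G$-invariant set. Choose $x$ in it as in Proposition \ref{bfm}, fix $u\in\G_x$, and write $\iota=\iota_u$. We will verify the hypotheses of Proposition \ref{near} at $x$, which gives a contradiction.

First, $\g_x\ne\g$. Otherwise, by \eqref{isotropy}, $\iota$ would embed $\g$ into $\p$, and hence into $\so(p,q)$. By Lemma \ref{free} we have $\g_x\neq0$, and there is an $\fa$-eigenvector $0\ne e\in\g_x\cap\n$. Let $\vf$ be as in Proposition \ref{hom}. Then $\vf(e)=\iota(e)\neq0$, so Lemma \ref{structure} applies to $\vf$. Let $v$ span $\ell$. We regard $\Hom(\g,\fo)$ as a $\g$-module, with $X$ acting as $(X,\vf X)$.

\medskip\noindent\emph{Lifting $\s$ to $\h_u$.}
The algebra $\h_u$ is the stabiliser of a vector and a line. So it contains the hyperbolic parts of its elements. Let $\ft'$ be a maximal subspace of $\h_u\cap(\fa\oplus\p)$ consisting of commuting hyperbolic elements. Since $\ft'$ acts diagonalisably on $\h_u$, each $a\in\fa$ has a lift to $\h_u$ that commutes with $\ft'$. The hyperbolic part of this lift is again a lift of $a$, and it lies in $\ft'$ by maximality. Hence there is a linear map $\gamma:\fa\to\fc$ with
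\[
(a,\vf(a)+\gamma(a))\in\ft'\qquad\text{for all }a\in\fa .
\]
The elements $\gamma(a)$ commute and are hyperbolic. Decomposing $\h_u$ under these lifts of $\fa$, we find for each positive restricted root $\alpha$ and each $X\in\g_\alpha$ an element $c_X\in\fc$ with
\begin{equation}\label{lift}
(X,\vf X+c_X)\in\h_u,\qquad [\gamma(a),c_X]=\alpha(a)\,c_X\quad\text{for all }a\in\fa .
\end{equation}
We distinguish two cases.

\medskip\noindent\emph{Case 1: $c_X=0$ whenever $\alpha$ is simple.}
The simple root spaces generate $\n$, so $(X,\vf X)\in\h_u$ for all $X\in\n$. Thus $\n$ annihilates $\iota$, and $\vf(\n)v=0$ because $\vf(\n)\subset\p$ consists of nilpotent elements.

Let $a\in\fa$ be the element on which all simple roots take the value $1$. Then $\fu(a)=\n$, and $a$ is conjugate to $-a$. By Lemma \ref{structure}(2), $\vf(a)$ therefore has the same largest eigenvalue $\lambda>0$ on all irreducible submodules of $V_1$. By Lemma \ref{epi} we have $v=v_1+v_0$, with $\vf(a)v_1=\lambda v_1$ and $v_0\in V_0$. Since $v$ and $v_1$ are null and $V_0$ is definite, $v_0=0$.

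Applying Lemma \ref{epi} to $\Hom(\g,\fo)$ gives $\iota=\iota_0+\delta$. Here $\iota_0$ is $\g$-invariant, and $\delta$ is a sum of eigenvectors of $a$ with positive eigenvalues. In other words, $\iota_0$ preserves the eigenvalues of $a$ and $\delta$ raises them strictly. Comparing eigencomponents in $\iota(e)=\vf(e)$ gives $\iota_0(e)=\vf(e)$. So the map of $\g$-modules $\iota_0-\vf$ has non-zero kernel, and $\iota_0=\vf$.

For $X\in\fe(a)$, the operator $\delta(X)$ strictly raises the eigenvalues of $\vf(a)$ on $V$, so it annihilates $v$. Hence $\iota(X)v=\vf(X)v\in\ell$, that is, $\fe(a)\subset\g_x$. Moreover, $\iota(a)=\vf(a)+\delta(a)$ has the same eigenvalues as $\vf(a)$, and it acts on $\ell$ by the largest one, $\lambda$.

\medskip\noindent\emph{Case 2: $c_X\neq0$ for some $X\in\g_\alpha$ with $\alpha$ simple.}
By \eqref{lift}, $\gamma\ne0$. Lemma \ref{structure} shows that $V_1\simeq U\oplus U$, that $\g$ has real rank at least $2$, and that $\gamma(a)=\pm\frac12\alpha(a)z$ for all $a\in\fa$.

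Let $a\in\fa$ be the element with $\alpha(a)=0$ on which all other simple roots take the value $1$. Then $a\neq0$ and $\gamma(a)=0$. By \eqref{lift}, $c_Y=0$ for all root vectors $Y\in\fu(a)$. So $(Y,\vf Y)\in\h_u$ for all $Y\in\fe(a)$. By Lemma \ref{epi}, $\iota$ is a map of $\g$-modules. Since $\iota(e)=\vf(e)$, we get $\iota=\vf$, and therefore $\fe(a)\subset\g_x$.

The vector $v$ is an eigenvector of $\vf(a)$ annihilated by $\vf(\fu(a))$. Being null, it does not lie in $V_0$, so it generates a submodule containing a copy of $U$. By Lemma \ref{epi}, its eigenvalue is the largest eigenvalue of $\vf(a)$ on $U$, and hence on $V$.

\medskip
In both cases Proposition \ref{near} shows that $x$ has a conformally flat neighbourhood. This contradicts the choice of $x$.\qed

\subsection{Proof of Theorem \ref{global}}
By Theorem \ref{flat} there is a developing map $\widetilde M\to\Mob^{p,q}$, with holonomy group $\Gamma\subset\mathrm{PO}(V)$. By Liouville's theorem it relates the lifts of the vector fields in $\g$ to those of a subalgebra $\vf(\g)\subset\fo$. The lifted fields are invariant under deck transformations, so $\Gamma$ centralises $\vf(\g)$.

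By assumption, the second alternative in Lemma \ref{structure}(2) does not occur. So $\Gamma$ lies in a compact group and preserves a Riemannian metric on $\Mob^{p,q}$. The pull-back of this metric descends to the closed manifold $M$, and is therefore complete. Hence the developing map is a covering. For $p\ge2$ the universal cover of $\Mob^{p,q}$ is the compact manifold $S^p\times S^q$, which gives the last claim.\qed

\begin{rem}\label{sharp}
Let $\mathrm{SL}_m\R$, $m\ge5$, act on $V=\R^m\oplus(\R^m)^*$, so that $p=q=m-1$. The null lines $[w+\xi]$ with $w\neq0$ and $\xi\ne0$ form a proper open subset of $\Mob^{p,q}$. Its quotient by the group generated by $[w+\xi]\mapsto[2w+\frac12\xi]$ is a closed manifold on which $\mathrm{SL}_m\R$ acts. The hypothesis of Theorem \ref{flat} holds, by Corollary \ref{index}, but the developing map is not surjective. So the additional condition in Theorem \ref{global} is needed.

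The hypothesis of Theorem \ref{flat} is needed as well. For a torsion-free cocompact lattice $\Gamma\subset G$, the group $G$ acts isometrically on $G/\Gamma$ with the Killing metric. This metric is not conformally flat if $\dim G>3$.
\end{rem}

\subsection{Proof of Corollaries \ref{index} and \ref{f4}}
Put $r=r(\g)$. By Theorem \ref{embedding}, the index is at least $r-1$. The M\"obius spheres $\Mob^{r-1,q}$ with $q$ large attain this value. If $p=r-1$, then $\g$ does not embed into $\so(p,q)$, and Theorem \ref{flat} applies.

It remains to check the table. In an orthogonal representation, the positive eigenspaces of a hyperbolic element span an isotropic subspace. For split $\g$, the index of the representation is therefore at least half the number of its non-zero weights, counted with multiplicity. These weights are permuted by the Weyl group and by $-1$.

For $\mathfrak{sl}_m\R$ with $m\ge5$, and for the types $G_2$, $F_4$, $E_6$ and $E_8$, the smallest sets with this invariance have $2m$, $6$, $24$, $54$ and $240$ elements. For $E_7$, a non-trivial representation has at least $126$ non-zero weights unless it is a sum of trivial and $56$-dimensional ones. The latter is symplectic, so it occurs with even multiplicity in an orthogonal representation, which then has at least $112$ non-zero weights. These bounds are attained by $U\oplus U^*$ with $\dim U=m$, $27$ and $56$, and by the representations of $\g_{2(2)}$, $\mathfrak{f}_{4(4)}$ and $\fe_{8(8)}$ on $\R^{3,4}$, $\R^{12,14}$ and $\R^{120,128}$.

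For $\mathfrak{f}_{4(-20)}$, the invariant form on the $26$-dimensional representation has signature $(10,16)$, up to sign. Every other non-trivial irreducible representation has all roots among its weights, and $15$ of these are positive on a generator of $\fa$. Hence $r=10$, which completes the proof of Corollary \ref{index}.

In Corollary \ref{f4}, Theorem \ref{embedding} gives $q+11\ge26$. Since $\mathfrak{f}_{4(-20)}$ does not embed into $\so(9,q)$ and has no non-trivial representation of dimension $10$, Theorem \ref{global} applies.\qed

\end{document}
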